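\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\G{{\mathcal G}}
\def\P{{\mathcal P}}
\def\A{{\mathcal N}}

\begin{document}

\title[$l^p$ decouplings via the bush argument]{$l^p$ decouplings for hypersurfaces via the bush argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Bourgain--Demeter $l^p$ decoupling theorem for $C^2$ hypersurfaces with nonzero Gaussian curvature, in all dimensions and in the full range of $p$. It uses no multilinear estimate, no broad--narrow analysis and no induction on the dimension.
\end{abstract}
\maketitle

\section{Statements of results}

Fix $n\ge 2$ and a compact $C^2$ hypersurface $S\subset\R^n$, possibly with boundary, whose Gaussian curvature never vanishes. Its principal curvatures may have either sign. For $0<\delta<1$, write $\A_\delta$ for the set of points at distance less than $\delta$ from $S$. Cover $\A_\delta$ by a finitely overlapping collection $\P_\delta$ of rectangular boxes $\theta$, with $n-1$ sides comparable to $\delta^{1/2}$ and one side comparable to $\delta$. As usual, the boxes are tangent to $S$, in the sense that they lie in $\A_{O(\delta)}$. Define $f_\theta$ by $\widehat{f_\theta}=1_\theta\widehat f$.

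The notation $A\lesssim B$ stands for $A\le CB$. The constant may depend on $n$, $p$, the surface, the constants of the cover and any parameter shown as a subscript, but never on a scale.

The purpose of this note is to give a simpler proof of the following theorem of Bourgain and Demeter \cite{BD2}.

\begin{theorem}
\label{t1}
Let $\frac{2(n+1)}{n-1}\le p<\infty$ and $\epsilon>0$. Every $f\in L^p(\R^n)$ with Fourier support in $\A_\delta$ satisfies
\begin{equation}
\label{main}
\|f\|_p\lesssim_\epsilon \delta^{\frac np-\frac{n-1}{2}-\epsilon}\Big(\sum_{\theta\in\P_\delta}\|f_\theta\|_p^p\Big)^{1/p}.
\end{equation}
\end{theorem}

The same argument covers $2\le p\le\frac{2(n+1)}{n-1}$, with the factor $\delta^{-\frac{n-1}2(\frac12-\frac1p)-\epsilon}$. It applies to the graph of any function with bi-Lipschitz gradient, see Theorem \ref{t2}. Since it does not see the signs of the curvatures, it does not give the stronger $l^2$ decoupling that holds for elliptic surfaces \cite{BD1}.
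\bigskip

The proof in \cite{BD2} relies on the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}, the broad--narrow method of Bourgain and Guth \cite{BG}, and the iteration from \cite{BD1}. It also needs an induction on the dimension, involving possibly degenerate hyperplane sections, and an approximation of $S$ by quadrics. The later treatments \cite{GZ}, \cite{GOZZ} streamline and generalize this scheme, while keeping a multilinear Kakeya-type input and a lower dimensional input. Other proofs are known in low dimensions, see \cite{Li}, \cite{GMW}, \cite{Du} for $n=2$ and \cite{DW} for $n=3$. Oh \cite{Oh} derives the theorem for paraboloids in $\R^{2m-1}$ from the restriction conjecture in $\R^m$, which gives a very short proof when $n=3$.

The proof below is the same in every dimension and uses none of these results. Its tools are Plancherel's theorem, Riesz--Thorin interpolation, parabolic rescaling and a greedy selection of bushes. Curvature enters once, through the fact that few tubes pass through two distant points.

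The closest earlier work is Wolff's original approach to decoupling \cite{W}, which was developed in \cite{LW}, \cite{LP}, \cite{GS}. In particular, {\L}aba and Pramanik \cite{LP} obtained \eqref{main} for smooth $S$ and $p>2+\frac8{n-1}$. From these papers we take the passage through an intermediate scale, and the use of Bourgain's bush argument \cite{Bo} to shorten the wave packets at that scale. There, the shortening is possible when $|f|$ is large compared with the number of packets, and this condition restricts the range of $p$.

What we add is a treatment of the part of $f$ that cannot be shortened. We show that the number of its packets through a point is smaller, by a power of the scale, than the square root of the corresponding number for $f$. An induction on this multiplicity then reaches the sharp exponent $2+\frac4{n-1}$.

Three further devices have precedents. Multiplicity is a parameter in the refined decoupling inequality of \cite{GIOW}. Sorting packets by an amplitude threshold is the pruning step of \cite{GMW}. Frequency localization is often measured by derivatives rather than by Fourier support, see \cite{Du} for a recent instance in decoupling. Here this lets us work with compactly supported functions, so that there are no weights or error terms.

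\section{An $l^p$ decoupling for graphs}

In this section we prove a version of Theorem \ref{t1} suited to induction. There are two stages. We first obtain an inequality between decoupling constants at the scales $N^2$ and $N$, and then compare exponents. The reader should think of $N$ as $\delta^{-1/2}$.

Put $d=n-1$ and write points of $\R^n$ as $x=(y,t)\in\R^d\times\R$. Fix $2\le p<\infty$ and $L\ge1$, and set
$$\alpha=\max\Big\{d\Big(\frac p2-1\Big),\;d(p-2)-2\Big\}.$$
Let $\G$ be the class of real $C^1$ functions $\varphi$, each defined on some open convex neighborhood of $0$ in $\R^d$, such that $\nabla\varphi(0)=0$ and
\begin{equation}
\label{bilip}
L^{-1}|\xi-\xi'|\le|\nabla\varphi(\xi)-\nabla\varphi(\xi')|\le L|\xi-\xi'|.
\end{equation}
In this section, implicit constants depend only on $n,p,L$ and on the number of derivatives involved, unless stated otherwise.

Given $\varphi\in\G$ and a real number $N\ge1$, an {\em $N$-cap} is a pair $\theta=(\xi,N)$, where the center $\xi=\xi_\theta$ lies in the domain of $\varphi$ and $|\xi|\le1$. It represents the piece of the graph over the ball $B(\xi,1/N)$. We attach to $\theta$ a plane wave and a linear map,
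$$e_\theta(y,t)=e^{i(y\cdot\xi+t\varphi(\xi))},\qquad A_\theta(y,t)=\Big(\frac{y+t\nabla\varphi(\xi)}{N},\frac t{N^2}\Big),$$
and the constant coefficient operators
\begin{align*}
Z_{\theta,j}&=N(\partial_{y_j}-i\xi_j),\qquad 1\le j\le d,\\
Z_{\theta,n}&=N^2\big(\partial_t-i\varphi(\xi)-\nabla\varphi(\xi)\cdot(\nabla_y-i\xi)\big).
\end{align*}
These are the partial derivatives in the coordinates adapted to $\theta$. That is, for each multi-index $a$,
\begin{equation}
\label{coord}
Z_\theta^a\big(e_\theta\cdot(F\circ A_\theta)\big)=e_\theta\cdot\big((\partial^aF)\circ A_\theta\big).
\end{equation}
For an integer $k\ge0$ let
$$|f|_{\theta,k}(x)=\sum_{|a|\le k}|Z_\theta^af(x)|,\qquad \|f\|_{\theta,k}=\big\||f|_{\theta,k}\big\|_{L^p(\R^n)}.$$

\begin{definition}
A set $\Theta$ of $N$-caps is separated if its centers are at mutual distance at least $1/N$. A family at scale $N$ is a collection $(f_\theta)_{\theta\in\Theta}$ of functions in $C_c^\infty(\R^n)$ indexed by such a set. It has multiplicity at most $\mu$ if no point lies in the supports of more than $\mu$ of the $f_\theta$.
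\end{definition}

Let $D_k(N,\mu)$ be the least constant for which
\begin{equation}
\label{defD}
\Big\|\sum_\theta f_\theta\Big\|_p^p\le D_k(N,\mu)\sum_\theta\|f_\theta\|_{\theta,k}^p
\end{equation}
holds for all $\varphi\in\G$ and all families at scale $N$ of multiplicity at most $\mu$. Write $D_k(N)=D_k(N,\infty)$. A separated set has at most $(3N)^d$ elements, so H\"older's inequality shows that
\begin{equation}
\label{triv}
D_k(N,\mu)\le\min\{\mu,(3N)^d\}^{p-1}.
\end{equation}

\begin{theorem}
\label{t2}
For each $\epsilon>0$ there is $k$ such that $D_k(N)\lesssim_\epsilon N^{\alpha+\epsilon}$ for all $N\ge1$.
\end{theorem}

We need three short lemmas. The first concerns a change of scale. Given a separated set of $N$-caps and $1\le M\le N$, take a maximal $1/M$-separated subset of its centers. These points are the centers of a separated set of $M$-caps $\tau$. Assign each $\theta$ to one $\tau$ with $|\xi_\theta-\xi_\tau|\le1/M$, and write $\theta\prec\tau$. We call this {\em grouping into $M$-caps}. Each $\tau$ receives at most $(3N/M)^d$ caps $\theta$.

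\begin{lemma}
\label{l1}
Group a family $(f_\theta)$ at scale $N$ into $M$-caps. If $\theta\prec\tau$ and $h$ is smooth, then pointwise
\begin{equation}
\label{nest}
|Z_\tau^ah|_{\theta,k}\lesssim|h|_{\theta,k+|a|},\quad\text{and in particular}\quad |h|_{\tau,k}\lesssim|h|_{\theta,k}.
\end{equation}
Moreover, for each $\tau$ and all $l,m\ge0$,
\begin{equation}
\label{resc}
\Big\|\sum_{\theta\prec\tau}f_\theta\Big\|_{\tau,m}^p\lesssim D_l(N/M)\sum_{\theta\prec\tau}\|f_\theta\|_{\theta,l+m}^p.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\xi_\theta-\xi_\tau$ and $w=\nabla\varphi(\xi_\theta)-\nabla\varphi(\xi_\tau)$. From the definitions,
\begin{align*}
Z_{\tau,j}&=\frac MNZ_{\theta,j}+iMv_j,\qquad 1\le j\le d,\\
Z_{\tau,n}&=\frac{M^2}{N^2}Z_{\theta,n}+\frac{M^2}N\sum_{j=1}^dw_jZ_{\theta,j}+iM^2\big(\varphi(\xi_\theta)-\varphi(\xi_\tau)-\nabla\varphi(\xi_\tau)\cdot v\big).
\end{align*}
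Since $|v|\le1/M$, the upper bound in \eqref{bilip} makes all the coefficients $O(1)$. This gives \eqref{nest}.

The second assertion is parabolic rescaling. The function
$$\tilde\varphi(\omega)=M^2\big(\varphi(\xi_\tau+\omega/M)-\varphi(\xi_\tau)\big)-M\nabla\varphi(\xi_\tau)\cdot\omega$$
belongs to $\G$. The pairs $\tilde\theta=(M(\xi_\theta-\xi_\tau),N/M)$ with $\theta\prec\tau$ form a separated set of caps for $\tilde\varphi$, and substitution gives
$$A_\theta=A_{\tilde\theta}A_\tau,\qquad e_\theta=e_\tau\cdot(e_{\tilde\theta}\circ A_\tau).$$
Write any $h_\theta\in C_c^\infty$ as $h_\theta=e_\tau\cdot(H_\theta\circ A_\tau)$. Then $|h_\theta|_{\theta,l}=|H_\theta|_{\tilde\theta,l}\circ A_\tau$ by \eqref{coord}. Applying \eqref{defD} to the $H_\theta$ and changing variables, we get
$$\Big\|\sum_{\theta\prec\tau}h_\theta\Big\|_p^p\le D_l(N/M)\sum_{\theta\prec\tau}\|h_\theta\|_{\theta,l}^p.$$
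Now take $h_\theta=Z_\tau^af_\theta$ for $|a|\le m$ and use \eqref{nest}.
\end{proof}

The second lemma is the usual flat decoupling, which for $q=2$ is orthogonality. It involves the operator
$$P_\theta=\prod_{j=1}^d(1+Z_{\theta,j}).$$
Note that $P_\theta$ contains no derivative in $t$.

\begin{lemma}
\label{l2}
For each family $(h_\theta)_{\theta\in\Theta}$ at scale $N$ and each $2\le q<\infty$,
$$\Big\|\sum_{\theta}h_\theta\Big\|_q^q\lesssim_q(\#\Theta)^{q-2}\sum_{\theta}\|P_\theta h_\theta\|_q^q.$$
\end{lemma}

\begin{proof}
The operator $1+Z_{\theta,j}$ is inverted by convolution in $y_j$ with the kernel $N^{-1}e^{-r/N}e^{i\xi_{\theta,j}r}1_{r>0}$, whose $L^1$ norm is $1$. Hence the map $(g_\theta)\mapsto\sum_\theta P_\theta^{-1}g_\theta$ has norm at most $\#\Theta$ from $l^\infty(L^\infty)$ to $L^\infty$. By separation, the symbols of the $P_\theta^{-1}$ satisfy
$$\sum_\theta\prod_{j=1}^d|1+iN(\zeta_j-\xi_{\theta,j})|^{-2}\lesssim1\qquad\text{for all }\zeta.$$
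By Plancherel and Cauchy--Schwarz, the same map has norm $O(1)$ from $l^2(L^2)$ to $L^2$. Interpolate, and take $g_\theta=P_\theta h_\theta$.
\end{proof}

For an $N$-cap $\tau$, let $\T_\tau$ be the collection of tubes
$$T=A_\tau^{-1}(z+[-1,1]^n),\qquad z\in\Z^n.$$
Each has volume $|T|=2^nN^{d+2}$ and, since $|\nabla\varphi(\xi_\tau)|\le L$, diameter $O(N^2)$. A point lies in at most $3^n$ tubes of $\T_\tau$. We also partition $\R^n$ into cubes $Q$ of side $N^2$.

The third lemma is the bush argument. It is the only place where the lower bound in \eqref{bilip} is used.

\begin{lemma}
\label{l3}
Let $1\le K\le N$ and $\nu>0$. Consider a finite collection of tubes from $\bigcup_\tau\T_\tau$, where $\tau$ runs over a separated set of $N$-caps. Assume that each cube $Q$ contains the centers of at most $\nu^2$ of them. Then one can choose a number $t_T\in\R$ for each tube so that no point lies in more than $C_0K^{2d}\nu$ of the sets
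$$\{(y,t)\in T:\;|t-t_T|\ge(N/K)^2\}.$$
Here $C_0$ depends only on $n$ and $L$.
\end{lemma}

\begin{proof}
If some point lies in more than $\nu$ tubes, remove all the tubes through it. Call them a bush, with that point as root. Repeat with the remaining tubes for as long as possible. For $T$ in a bush, let $t_T$ be the last coordinate of the root. The tubes left at the end cover each point at most $\nu$ times, and for them we put $t_T=0$.

Fix $x=(y,t)$. If a bush has a tube containing $x$, then all its tubes have their centers within $O(N^2)$ of $x$. Only $O(\nu^2)$ tubes have this property. The bushes are disjoint collections of more than $\nu$ tubes each, so $O(\nu)$ bushes reach $x$.

Take one of them, with root $(y',t')$. It contributes to the count at $x$ only if $|t-t'|\ge(N/K)^2$. If $T\in\T_\tau$ contains both $x$ and the root, then
$$|y-y'+(t-t')\nabla\varphi(\xi_\tau)|\lesssim N.$$
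This confines $\nabla\varphi(\xi_\tau)$, and by \eqref{bilip} also $\xi_\tau$, to a ball of radius $O(K^2/N)$. So the bush contributes $O(K^{2d})$ tubes.
\end{proof}
\bigskip

We come to the main step. We will split the wave packets at the intermediate scale into light and heavy ones, and split each heavy packet into the part near $t_T$ and the part far from it. These three pieces give the three terms below. The first two account for the two expressions in the definition of $\alpha$. In the third, the multiplicity is governed by $\nu$, which will be taken a little smaller than $\mu^{1/2}$.

\begin{proposition}
\label{p1}
For all $k,l\ge0$ there is $k'$ such that, whenever $1\le K\le N$ and $0<\mu,\nu<\infty$,
\begin{multline*}
D_{k'}(N^2,\mu)\lesssim D_l(N)\Big[\Big(\frac{N^d\mu}{\nu^2}\Big)^{\frac p2-1}+K^{d(p-2)-2}D_l(N/K)\\
+K^{2kp}D_k(N,C_0K^{2d}\nu)\Big].
\end{multline*}
\end{proposition}

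\begin{proof}
Put $m=k+l+d$ and $k'=2m+n$. Let $(f_\theta)$ be a family at scale $N^2$ of multiplicity at most $\mu$, and write
$$f=\sum_\theta f_\theta,\qquad E=\sum_\theta\|f_\theta\|_{\theta,k'}^p,\qquad G=\sum_\theta|f_\theta|_{\theta,k'}^2.$$
At each point at most $\mu$ terms of $G$ are nonzero, so by H\"older's inequality
\begin{equation}
\label{G}
\int G^{p/2}\le\mu^{\frac p2-1}E.
\end{equation}

Group the $\theta$ into $N$-caps $\tau$ and let $f_\tau=\sum_{\theta\prec\tau}f_\theta$. Fix $\chi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For the tube $T\in\T_\tau$ with index $z$, define the wave packet and its amplitude by
$$f_T(x)=\chi(A_\tau x-z)f_\tau(x),\qquad b_T=\frac1{|T|}\int_T|f_\tau|_{\tau,m+n}.$$
Then $f=\sum_Tf_T$, and only finitely many $b_T$ are nonzero. Every $F\in C_c^\infty(\R^n)$ satisfies $\|F\|_\infty\le\|\partial_1\cdots\partial_nF\|_1$. Together with \eqref{coord} and the Leibniz rule, this gives
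\begin{equation}
\label{amp}
|f_T|_{\tau,m}\lesssim b_T1_T.
\end{equation}
Also, by H\"older's inequality and \eqref{resc},
\begin{equation}
\label{lp}
\sum_Tb_T^p|T|\lesssim\sum_\tau\|f_\tau\|_{\tau,m+n}^p\lesssim D_l(N)E.
\end{equation}

We next bound the amplitudes in $l^2$. Let $\T(Q)$ consist of the tubes, from all the $\T_\tau$, that are centered in $Q$, and put
$$B_Q=\sum_{T\in\T(Q)}b_T^2.$$
Choose a smooth $\psi_Q$ that equals $1$ on these tubes, is supported in a fixed dilate $Q^*$ of $Q$, and satisfies $|\partial^a\psi_Q|\lesssim N^{-2|a|}$. Since $\theta$ is an $N^2$-cap, the Leibniz rule gives $|P_\theta(\psi_Qh)|\lesssim1_{Q^*}|h|_{\theta,d}$. Hence Lemma \ref{l2} with $q=2$, followed by \eqref{nest}, shows that for $|a|\le m+n$
$$\|\psi_QZ_\tau^af_\tau\|_2^2\lesssim\sum_{\theta\prec\tau}\|P_\theta(\psi_QZ_\tau^af_\theta)\|_2^2\lesssim\sum_{\theta\prec\tau}\int_{Q^*}|f_\theta|_{\theta,k'}^2.$$
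We sum over $a$ and $\tau$, and use $b_T^2|T|\le\int_T|f_\tau|_{\tau,m+n}^2$. The result is $N^{d+2}B_Q\lesssim\int_{Q^*}G$. As $|Q|=N^{2d+2}$, this reads
\begin{equation}
\label{BQ}
B_Q\lesssim N^dG_Q,\qquad\text{where }G_Q=\frac1{|Q^*|}\int_{Q^*}G.
\end{equation}

Call $T\in\T(Q)$ {\em heavy} if $b_T^2>B_Q/\nu^2$, and {\em light} otherwise. Each $\T(Q)$ contains at most $\nu^2$ heavy tubes, so Lemma \ref{l3} provides numbers $t_T$ for the heavy tubes. Fix $\rho\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and let
$$\rho_T(y,t)=\rho\Big(\frac{t-t_T}{(N/K)^2}\Big).$$
We split
$$f=\sum_{T\text{ light}}f_T+\sum_{T\text{ heavy}}\rho_Tf_T+\sum_{T\text{ heavy}}(1-\rho_T)f_T=f^{\rm light}+f^{\rm near}+f^{\rm far}.$$
A subscript $\tau$ on one of these three functions means that the sum is restricted to $\T_\tau$. In each of the three estimates we use the bounded overlap of $\T_\tau$.
\medskip

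{\em The light part.} By \eqref{amp}, the definition of a light tube, and \eqref{BQ},
\begin{align*}
\sum_\tau\|f^{\rm light}_\tau\|_{\tau,l}^p\lesssim\sum_{T\text{ light}}b_T^p|T|&\lesssim\sum_Q\Big(\frac{B_Q}{\nu^2}\Big)^{\frac p2-1}N^{d+2}B_Q\\
&\lesssim\Big(\frac{N^d}{\nu^2}\Big)^{\frac p2-1}\sum_Q|Q|\,G_Q^{p/2}.
\end{align*}
The last sum is $O(\int G^{p/2})$, by Jensen's inequality and the bounded overlap of the $Q^*$. So \eqref{defD} and \eqref{G} give
\begin{equation}
\label{light}
\|f^{\rm light}\|_p^p\lesssim D_l(N)\Big(\frac{N^d\mu}{\nu^2}\Big)^{\frac p2-1}E.
\end{equation}

{\em The near part.} Group the $\tau$ into $N/K$-caps $\sigma$, and let $g_\sigma=\sum_{\tau\prec\sigma}f^{\rm near}_\tau$. For a heavy tube $T$, the set
$$T'=\{(y,t)\in T:\;|t-t_T|\le2(N/K)^2\}$$
has volume at most $2K^{-2}|T|$. In the coordinates $u=A_\sigma x$, the cutoff $\rho_T$ is a translate of $\rho(u_n)$, so its derivatives are $O(1)$. It also commutes with $P_\tau$. Thus, for $T\in\T_\tau$ with $\tau\prec\sigma$ and for $|a|\le l$,
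$$|P_\tau Z_\sigma^a(\rho_Tf_T)|=|Z_\sigma^a(\rho_TP_\tau f_T)|\lesssim1_{T'}|P_\tau f_T|_{\sigma,l}\lesssim1_{T'}|f_T|_{\tau,l+d}\lesssim b_T1_{T'},$$
where the last two steps are \eqref{nest} and \eqref{amp}. There are $O(K^d)$ caps $\tau\prec\sigma$. Lemma \ref{l2} with $q=p$, applied to the functions $Z_\sigma^af_\tau^{\rm near}$, therefore yields
$$\sum_\sigma\|g_\sigma\|_{\sigma,l}^p\lesssim K^{d(p-2)}\sum_{T\text{ heavy}}b_T^p|T'|\lesssim K^{d(p-2)-2}\sum_Tb_T^p|T|.$$
Using \eqref{defD} at scale $N/K$ and then \eqref{lp}, we get
\begin{equation}
\label{near}
\|f^{\rm near}\|_p^p\lesssim K^{d(p-2)-2}D_l(N/K)D_l(N)E.
\end{equation}

{\em The far part.} The function $(1-\rho_T)f_T$ is supported in the closed set appearing in Lemma \ref{l3}. So $(f_\tau^{\rm far})$ is a family at scale $N$ of multiplicity at most $C_0K^{2d}\nu$. In the coordinates $u=A_\tau x$, the cutoff $\rho_T$ is a translate of $\rho(K^2u_n)$. Hence \eqref{amp} gives
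$$|(1-\rho_T)f_T|_{\tau,k}\lesssim K^{2k}b_T1_T.$$
By \eqref{defD} and \eqref{lp},
\begin{equation}
\label{far}
\|f^{\rm far}\|_p^p\lesssim K^{2kp}D_k(N,C_0K^{2d}\nu)D_l(N)E.
\end{equation}
The proposition follows by adding \eqref{light}, \eqref{near} and \eqref{far}.
\end{proof}
\bigskip

The second stage is an induction on the multiplicity.

\begin{proof}[Proof of Theorem \ref{t2}]
For $s\ge0$ let
$$\gamma(s)=\inf_k\,\limsup_{N\to\infty}\frac{\log D_k(N,N^s)}{\log N},$$
and define $\gamma$ in the same way with $D_k(N)$ in place of $D_k(N,N^s)$. By \eqref{triv} we have $\gamma\le d(p-1)$ and $\gamma(0)\le0$. Since no family has more than $(3N)^d$ members, $\gamma(s)=\gamma$ for $s>d$. We must show that $\gamma\le\alpha$.

Suppose that $\gamma>\alpha$, and put $c=\frac{\gamma-\alpha}{2p}$. We claim that for every $s\ge0$
\begin{equation}
\label{step}
\gamma(s)<\gamma\quad\Longrightarrow\quad\gamma(s+c)<\gamma.
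\end{equation}
As $\gamma(0)\le0\le\alpha<\gamma$, finitely many applications of \eqref{step} give $\gamma(s)<\gamma$ for some $s>d$, which is a contradiction.

To prove \eqref{step}, choose $k$ and $\beta<\gamma$ such that $D_k(N,N^s)\le N^\beta$ for large $N$. Then choose $0<\kappa<1$ so small that
$$2d\kappa<c,\qquad\beta+2kp\kappa<\gamma.$$
Finally, let $\epsilon>0$ and choose $l$ such that $D_l(N)\le N^{\gamma+\epsilon}$ for large $N$. Note that $k$, $\beta$ and $\kappa$ do not depend on $\epsilon$. Apply Proposition \ref{p1} with
$$\mu=(N^2)^{s+c},\qquad\nu=N^{s-c},\qquad K=N^\kappa.$$
For large $N$ we have $C_0K^{2d}\nu\le N^s$, and the three terms in the bracket satisfy
\begin{align*}
(N^{d+4c})^{\frac p2-1}&\le N^{\alpha+2c(p-2)}=N^{\gamma-4c},\\
K^{d(p-2)-2}D_l(N/K)&\le K^\alpha(N/K)^{\gamma+\epsilon}\le N^{\gamma-\kappa(\gamma-\alpha)+\epsilon},\\
K^{2kp}D_k(N,C_0K^{2d}\nu)&\le N^{\beta+2kp\kappa}.
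\end{align*}
It follows that
$$2\gamma(s+c)\le\gamma+2\epsilon+\max\{\gamma-4c,\;\gamma-\kappa(\gamma-\alpha),\;\beta+2kp\kappa\}.$$
The maximum is less than $\gamma$ and is independent of $\epsilon$. Taking $\epsilon$ small proves \eqref{step}.
\end{proof}

\section{$l^p$ decouplings for compact hypersurfaces}

It remains to deduce Theorem \ref{t1}. We use two classical facts about $L^p$ for $1<p<\infty$. The first is M.~Riesz's theorem that Fourier restriction to a rectangular box is bounded on $L^p$, uniformly over all boxes. The second is Bernstein's inequality $\|\partial^aF\|_p\lesssim_{a,C}\|F\|_p$, valid when $\widehat F$ is supported in $B(0,C)$.

Put $N=\delta^{-1/2}$. A ball of radius $O(1/N)$ meets only $O(1)$ boxes of $\P_\delta$. Indeed, the boxes meeting it overlap finitely, have volume comparable to $N^{-n-1}$, and lie in a portion of $\A_{O(\delta)}$ of volume $O(N^{-n-1})$. In particular $\#\P_\delta\lesssim N^d$.

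Order the boxes, and let $g_\theta$ be the Fourier restriction of $f$ to the part of $\theta$ not covered by earlier boxes. It is obtained from $f_\theta$ by applying the multipliers $1-1_{\theta'}$ for the $O(1)$ earlier boxes $\theta'$ that meet $\theta$. Hence
$$f=\sum_\theta g_\theta,\qquad\|g_\theta\|_p\lesssim\|f_\theta\|_p.$$
For bounded $N$ the theorem now follows from H\"older's inequality, so we assume that $N$ is large.

Near any of its points, and after a rigid motion, $S$ is contained in the graph of a $C^2$ function $\varphi$ with $\nabla\varphi(0)=0$ and invertible Hessian $H=D^2\varphi(0)$. On a small ball around $0$, of radius less than $1$, we have
$$\|D^2\varphi-H\|\le\tfrac12\|H^{-1}\|^{-1}.$$
So \eqref{bilip} holds on this ball for some $L$. By compactness, we can split $\P_\delta$ into $O(1)$ collections, each lying within $O(N^{-2})$ of one of finitely many such graphs. Rigid motions of frequency space preserve $L^p$ norms, so it suffices to treat one collection, with $\varphi\in\G$.

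For each box $\theta$ in the collection, choose $\xi_\theta$ so that $(\xi_\theta,\varphi(\xi_\theta))$ is at distance $O(N^{-2})$ from $\theta$. After a further splitting into $O(1)$ collections, the $\xi_\theta$ are $1/N$-separated. We identify $\theta$ with the cap $(\xi_\theta,N)$. By Taylor's formula, each $(\zeta',\zeta_n)\in\theta$ satisfies
$$|\zeta'-\xi_\theta|\lesssim N^{-1},\qquad|\zeta_n-\varphi(\xi_\theta)-\nabla\varphi(\xi_\theta)\cdot(\zeta'-\xi_\theta)|\lesssim N^{-2}.$$
This says that $g_\theta=e_\theta\cdot(F\circ A_\theta)$ with $\widehat F$ supported in $B(0,O(1))$. By \eqref{coord} and Bernstein's inequality,
$$\|g_\theta\|_{\theta,k}\lesssim_k\|g_\theta\|_p.$$

Inequality \eqref{defD} with $\mu=\infty$ extends by density from $C_c^\infty$ to the Sobolev space $W^{k,p}(\R^n)$, which contains the $g_\theta$. Applying Theorem \ref{t2} to each collection, we conclude that for every $2\le p<\infty$
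$$\|f\|_p^p\lesssim_\epsilon N^{\alpha+\epsilon}\sum_{\theta\in\P_\delta}\|f_\theta\|_p^p.$$
If $p\ge\frac{2(n+1)}{n-1}=2+\frac4d$, then $\alpha=d(p-2)-2$ and $N^{\alpha/p}=\delta^{\frac np-\frac{n-1}2}$. This proves Theorem \ref{t1}, including the endpoint. For smaller $p$ we have $N^{\alpha/p}=\delta^{-\frac{n-1}2(\frac12-\frac1p)}$, which is the bound stated after the theorem.

\end{document}
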